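# Covering polygons by rectangles: Erdős's ratio is unbounded, and the strip algorithm is a Θ(log log n)-approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked whether the minimum number of rectangles covering an orthogonal polygon is within a constant factor of the size of its largest antirectangle. We show that it is not: the ratio can be $\Omega(\log\log n)$ for polygons with $n$ vertices. We also improve the approximation ratio for covering polygons with holes by rectangles from $O(\sqrt{\log n})$ to $O(\log\log n)$. We do this by determining the worst-case ratio of the classical strip algorithm up to a constant factor.

## 1. Introduction

Polygons are orthogonal and connected, and may have holes. Rectangles are axis-parallel, and logarithms are binary. Let $\theta(P)$ be the least number of rectangles whose union is $P$. An *antirectangle* is a set of points of $P$, no two of which lie in a rectangle contained in $P$. Let $\alpha(P)$ be the largest size of an antirectangle. Clearly $\alpha\le\theta$.

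**The min–max question.** Chvátal asked whether $\theta=\alpha$. Szemerédi found a polygon with ratio $8/7$, and Erdős then asked whether $\theta/\alpha$ is bounded; see Chaiken, Kleitman, Saks and Shearer [3]. Győri proved that $\theta=\alpha$ for vertically convex polygons [6] and that $\theta<2\alpha$ for polygons without holes [7]. In general, Franzblau [5] proved $\theta=O(\alpha\log\alpha)$. To our knowledge, only constant lower bounds on the ratio were known.

**The algorithmic question.** Computing $\theta$ is APX-hard [2]. A *chord* is a maximal vertical segment of $P$ on a line through no vertex. Its *strip* is the rectangle obtained by extending it left and right as far as possible inside $P$. The *strip algorithm* outputs the distinct strips, which cover $P$ and can be found in polynomial time. Let $\sigma(P)$ be their number.

Franzblau [5] proved an approximation ratio of $O(\log\theta)$ for this heuristic. In 1999 Kumar and Ramesh [8] obtained $O(\sqrt{\log n})$, which has remained the best ratio for any polynomial-time algorithm [1, 10]. Basu Roy [1], who gives a PTAS for covering the boundary of a hole-free polygon, highlights both Erdős's question and this approximation gap.

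We prove the following.

**Theorem 1.** For every integer $k\ge1$ there is a polygon with at most $2^{2^{O(k)}}$ vertices and $\theta\ge k\alpha$.

**Theorem 2.** Every polygon satisfies $\sigma\le\big(4\lceil\log\log 4\theta\rceil+7\big)\,\theta$. Since $\theta=O(n)$, rectangle cover has a polynomial-time $O(\log\log n)$-approximation.

**Theorem 3.** For every integer $j\ge1$ there is a polygon that is a union of at most $2^{2^j}$ rectangles and has $\sigma\ge(j/4)\,\theta$.

Theorem 1 answers Erdős's question negatively. It also rules out the primal–dual algorithm asked for in [1], which would return a cover and an antirectangle of comparable sizes. Theorems 2 and 3 show that the worst-case ratio of the strip algorithm is $\Theta(\log\log n)$. All proofs are self-contained.

## 2. Proof of Theorem 1

The polygon will be a union of rectangles of two kinds, *tiles* and *windows*. Covering the windows takes many rectangles. However, the windows see each other according to copies of a graph with no large independent set, so an antirectangle meets few of them. The tiles provide these lines of sight, and the difficulty is that they could hold a large antirectangle themselves. We make the tiles far fewer than the windows by reusing each tile at many aspect ratios.

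Write $p\prec p'$ if both coordinates of $p$ are strictly smaller than those of $p'$. Let $\operatorname{box}(p,p')$ and $[p,p']$ be the open and closed rectangles with opposite corners $p,p'$. Fix
$$q=8k,\qquad L=q^2,\qquad M=q^L .$$

### 2.1 The base graph

Graphs of empty boxes with small independence ratio were found by Chen, Pach, Szegedy and Tardos [4]. Here is a short proof of the version we need.

**Lemma 4.** There is a graph $\Gamma$ on $M$ integer points, with distinct abscissae and distinct ordinates, such that:

1. $\Gamma$ has at most $LM/2$ edges.
2. Each edge joins points $p\prec p'$ for which $[p,p']$ contains no other vertex.
3. Each independent set has fewer than $2M/q$ vertices.

*Proof.* Give the points abscissae $1,\dots,M$. We choose the $L$ base-$q$ digits of their ordinates in $L$ rounds, most significant first.

In each round, classify the points by the digits chosen so far, and cut each class into blocks of $q$ points that are consecutive in abscissa. In each block choose a uniformly random perfect matching, and add its edges to $\Gamma$. Assign the digits $0,\dots,q-1$ bijectively to the block so that matched points get consecutive digits, the smaller going to the left point.

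The ordinates are distinct, and item 1 holds. A point in the closed box of a matched pair is in the same class, hence in the same block, and has one of the pair's two digits. This proves item 2.

Fix a set $S$ of at least $2M/q$ points, and condition on the earlier rounds. In a block with $s$ points of $S$, reveal their partners one at a time. No two of them are matched with probability at most
$$\prod_{i=1}^s\Big(1-\frac{s-i}{q}\Big)\le e^{-s(s-1)/(2q)}.$$
Over the $M/q$ blocks, $s$ has mean at least $2$, and by convexity so does $s(s-1)$. Thus $S$ stays independent through one round with probability at most $e^{-M/q^2}$, and through all rounds with probability at most $e^{-M}$. A union bound over the at most $2^M$ sets proves item 3. ∎

### 2.2 Scenes

A *scene* consists of the following data.

- A bounded set $X\subset\mathbb R^2$ that is a finite union of products of intervals. Its closure is $\overline X$.
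- Two finite lists of open rectangles contained in $X$, the *tiles* and the *windows*.
- A finite set of *sites*, with distinct abscissae and distinct ordinates. Each site is a *mark*, a *port* or a *socket*. There is one mark for each window, lying in that window. Ports and sockets are called *pins*, and lie in $\overline X\setminus X$.
- A direction N, S, E or W for each port, in which that port is backed. A pin $z$ is *backed* in direction $d$ if some tile contains an initial segment of the open ray from $z$ in direction $d$.
- A label $(i,p)$ for each window and each socket, where $i$ names a *group* and $p$ is a vertex of $\Gamma$.

We require four conditions.

**(S1)** If $a\prec b\prec c$ are sites, then $\operatorname{box}(a,c)\not\subseteq\overline X$.

**(S2)** If $a,b$ are distinct $\prec$-incomparable marks and $\operatorname{box}(a,b)\subseteq\overline X$, then this box contains a pin.

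**(S3)** Within each group, all vertices of $\Gamma$ label equally many windows, and all label equally many sockets.

**(S4)** Let $p\prec p'$ be an edge of $\Gamma$. Let $a$ be a socket labelled $(i,p)$ or a point of a window labelled $(i,p)$, and let $a'$ be the same for $(i,p')$. Then $a\prec a'$ and $[a,a']\setminus\{a,a'\}\subseteq X$.

A scene is *complete* if $X$ is the union of its tiles and windows, every socket is backed in all four directions, and all four directions have equally many ports.

**Lemma 5.** A complete scene with $t$ tiles and $m\ge1$ windows yields a polygon with $O((t+m)^2)$ vertices and
$$\frac{\theta}{\alpha}\ge\frac{m/2}{t+2m/q}.$$

*Proof.* Cut each axis, at all coordinates of sides of tiles and windows, into points and open intervals. Each product of two such pieces is contained in $X$ or disjoint from it. Replace the products contained in $X$ by unit cells, keeping the order of rows and columns. Call the resulting board $P$. Rectangles of cells in $P$ correspond to products of intervals in $X$.

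Any two marks in a product of intervals contained in $X$ are comparable, by (S2). So there are at most two, by (S1). Hence $\theta(P)\ge m/2$.

Now take an antirectangle of $P$, and represent each of its points by a point of $X$ in the corresponding piece. Each tile and each window contains at most one representative. By (S4), the occupied windows of one group have labels forming an independent set of $\Gamma$. By (S3) and Lemma 4, they are at most a $2/q$ fraction of that group's windows. Hence $\alpha(P)\le t+2m/q$.

Since $X$ is open, $P$ has no $2\times2$ checkerboard pattern, so its components are polygons. Both $\theta$ and $\alpha$ add over components, so some component has the stated ratio. ∎

### 2.3 Splitting and opening sockets

Given a scene, insert a column of width one and a row of height one at every socket. Formally, let $\kappa:\mathbb R^2\to\mathbb R^2$ be the continuous, coordinatewise nondecreasing map that collapses these columns and rows again. Replace $X$, the tiles, the windows, the marks and the ports by their preimages. The preimage of a socket $z$ is a closed unit square $K_z$, disjoint from $\kappa^{-1}(X)$. We then treat all these squares in one of two ways.

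**Splitting.** Add $K_z$, except for its NW and SE corners, to the set. Its interior is a new window, marked at its centre. The two omitted corners are new sockets. All three inherit the label of $z$.

**Opening.** Add nothing to the set. Replace $z$ by four ports, at positions
$$(0,\tfrac13),\quad(\tfrac13,0),\quad(1,\tfrac23),\quad(\tfrac23,1)\tag{1}$$
in $K_z$, with directions W, S, E, N respectively.

**Lemma 6.** Splitting or opening a complete scene gives a scene. After splitting, each NW corner is backed to the north and west, and each SE corner is backed to the south and east.

*Proof.* The sites still have distinct coordinates. The preimages of the tiles backing $z$ give all the required backings. Condition (S3) is immediate. The new set $X'$ satisfies $\kappa(\overline{X'})\subseteq\overline X$.

*(S1).* Suppose $a\prec b\prec c$ and $\operatorname{box}(a,c)\subseteq\overline{X'}$. If their images under $\kappa$ are distinct, they violate (S1) in the old scene. So two of them lie in one square $K_z$. After splitting this is impossible, since the sites in $K_z$ are incomparable. After opening, the box of these two lies in the interior of $K_z$, which misses $\overline{X'}$. This is again a contradiction.

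*(S2).* If one of the two marks is the centre of $K_z$, their box contains the NW or SE corner of $K_z$. Otherwise both marks are old. The box of their images then contains an old pin, and the preimage of that pin contains a new pin.

*(S4).* The old condition applies to $\kappa(a),\kappa(a')$, and gives $a\prec a'$. Suppose $v\in[a,a']\setminus X'$. Then $\kappa(v)\in[\kappa(a),\kappa(a')]\setminus X$, so $\kappa(v)$ is a socket $z$ equal to $\kappa(a)$ or $\kappa(a')$, say the former. This cannot happen after opening. After splitting, $v$ is an omitted corner of $K_z$, while $a$ is an omitted corner or an interior point of $K_z$. Since $v\ge a$ coordinatewise, $v=a$. ∎

### 2.4 Borrowing tiles

Splitting creates windows whose boundaries are not yet covered by tiles. The next operation covers them with tiles that already belong to another scene.

Let $A$ and $G$ be scenes, with sets $X_A$ and $X_G$. Let $U$ be a nonempty set of sockets of $A$. Let $W\ne\emptyset$ be the set of ports of $G$ with direction $d\in\{\mathrm N,\mathrm S\}$. For small $\varepsilon>0$ put
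$$\pi(a,g)=(a_x+\varepsilon g_x,\ \ g_y+\varepsilon a_y).\tag{2}$$
The *product* is the union of the copies
$$A_w=\pi(A,w)\quad(w\in W),\qquad G_u=\pi(u,G)\quad(u\in U).$$
The copy $A_w$ lies within $O(\varepsilon)$ of the line $y=w_y$. The copy $G_u$ lies within $O(\varepsilon)$ of the line $x=u_x$.

Each copy brings its tiles, windows and sites, and gets its own group names. The site $\pi(u,w)$ belongs to both $A_w$ and $G_u$. It remains a socket, labelled as in $A_w$, and ceases to be a port. For $d\in\{\mathrm E,\mathrm W\}$, interchange the two axes throughout.

**Lemma 7.** For small $\varepsilon$, the product is a scene. Moreover, some tile contains the open ray from $\pi(u,w)$ in direction $d$ until beyond the bounding box of $A_w$.

*Proof.* By symmetry take $d$ vertical. Let $X'$ be the new set. Each site has the form $\pi(a,g)$, where $a,g$ are sites with $a\in U$ or $g\in W$. Distinct pairs give distinct coordinates. The only copies that come near $\pi(a,g)$ are $A_g$ and $G_a$, when these exist. Hence pins stay outside $X'$. Backings, (S3) and (S4) are inherited from the copies.

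*Claim. If the open box of two sites lies in $\overline{X'}$, then one copy has the box in its closure and contains both sites, as well as every site in the box.*

Let the sites be $\pi(a,g)$ and $\pi(a',g')$. If $a\ne a'$ and $g\ne g'$, the area of the box is bounded away from zero as $\varepsilon\to0$. This is impossible, because $X'$ has area $O(\varepsilon)$.

Suppose $g=g'$ and $a\ne a'$; the other case is symmetric. The box lies within $O(\varepsilon)$ of height $g_y$, and its width is bounded away from zero. The copies $G_u$ occupy columns of total width $O(\varepsilon)$. So $g\in W$, and the rest of the box lies in the closure of $A_g$.

It follows that $\operatorname{box}(a,a')\setminus\overline{X_A}$ lies in columns of total width $O(\varepsilon)$. This set is open and independent of $\varepsilon$. There are finitely many pairs of sites, so for sufficiently small $\varepsilon$ it must be empty. Finally, every site within $O(\varepsilon)$ of height $g_y$ belongs to $A_g$. This proves the claim.

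By the claim, (S1) and (S2) follow from the same conditions in the copies. Finally, the tile of $G$ backing $w$ contains a vertical segment of some fixed length, and $G_u$ preserves vertical lengths. The copy $A_w$ has height $O(\varepsilon)$, which gives the last assertion. ∎

### 2.5 The recursion

For a complete scene, let $t,m,s$ be its numbers of tiles, windows and sockets. Let $r$ be $s$ plus the number of ports per direction.

**Lemma 8.** From a complete scene with $s\ge1$ one can build a complete scene whose parameters satisfy
$$r'=r^4(r+4s),\qquad s'=2sr^4,\qquad \frac{t'}{r'}=\frac tr,\qquad \frac{m'}{r'}=\frac mr+\frac{s}{r+4s}.$$

*Proof.* Let $A$ be the split scene and $G$ the opened scene. Then $G$ has no sockets, and has $r$ ports in each direction. Starting from $A$, take four successive products with $G$. Each time, $U$ consists of all current copies of one kind of corner:

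1. the NW corners, with $d=\mathrm S$;
2. the NW corners, with $d=\mathrm E$;
3. the SE corners, with $d=\mathrm N$;
4. the SE corners, with $d=\mathrm W$.

By Lemmas 6 and 7, every socket is now backed in all four directions. Also, the boundary of every copy of a split square, apart from its two sockets, is covered by tiles. So the resulting set is the union of its tiles and windows.

The $i$-th product adds $r^{i-1}s$ copies of $G$, each later replicated $r^{4-i}$ times. The result therefore consists of $r^4$ copies of $A$ and $4r^3s$ copies of $G$. It has $2sr^4$ sockets. In each direction $r^4s$ ports were used up, leaving
$$r^4(r-s)+4r^4s-r^4s=r^4(r+2s).$$
So the scene is complete, and $r'=r^4(r+4s)$. Finally,
$$t'=(r^4+4r^3s)\,t,\qquad m'=(r^4+4r^3s)\,m+r^4s.\qquad∎$$

**The initial scene.** There are no windows. Each vertex $p$ of $\Gamma$ is a socket labelled $(1,p)$. The set $X$ is the union of the following tiles.

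- For each vertex $p$, the four open halves (upper, lower, left, right) of the square $p+(-\frac14,\frac14)^2$.
- For each edge $p\prec p'$, the two rectangles
$$(p_x,\,p'_x+\tfrac14)\times(p_y-\tfrac14,\,p'_y),\qquad (p_x-\tfrac14,\,p'_x)\times(p_y,\,p'_y+\tfrac14).$$
They cover $[p,p']\setminus\{p,p'\}$ and contain no vertex.
- $(L+4)M$ open unit squares, far from each other and from all other tiles in both coordinates. Each has four ports, placed as in (1) and directed into the square.

Conditions (S2)–(S4) are clear. For (S1), let $a\prec b\prec c$. If $b$ is a port, there are points outside $\overline X$ arbitrarily near it. If $b$ is a vertex, then $\operatorname{box}(a,c)$ contains $b+(-\frac12,\frac12)$. This point could lie in $\overline X$ only by lying in the closure of a tile of an edge $pp'$. That would force $b\in[p,p']\setminus\{p,p'\}$, contrary to Lemma 4.

So this is a complete scene, with $s=M$, $r=(L+5)M$ and $t\le2r$.

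**Conclusion of the proof.** Apply Lemma 8 repeatedly. The bound $t\le2r$ persists. Since $r'/s'=\frac12(r/s)+2$, after $j$ steps we have
$$r/s=4+(L+1)2^{-j}.$$
Once $2^j\ge L+1$, each step increases $m/r$ by at least $1/9$. After $\lceil\log(L+1)\rceil+72k$ steps we therefore have $m\ge8kr$, and
$$t+\frac{2m}{q}\le\frac m{4k}+\frac m{4k}=\frac m{2k}.$$
Lemma 5 gives a polygon with $\theta\ge k\alpha$. There were $O(k)$ steps, each with $r'\le5r^5$, and at the end $t+m=O(kr)$. So the polygon has at most $2^{2^{O(k)}}$ vertices. ∎

## 3. Proof of Theorem 2

Sweep a vertical line across an optimal cover. Its rectangles become intervals that are born and die, and chords become connected components of the living intervals. We bound the number of different components.

Consider an indexed family of $N$ closed intervals. Each interval $g$ is *alive* during its *lifetime* $(\beta(g),\delta(g))$, and all $2N$ birth and death times are distinct. Assume:

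**(M)** If $g\subseteq h$ are different members whose lifetimes meet, then $\beta(g)<\beta(h)$ and $\delta(h)<\delta(g)$.

A *cluster* is a subfamily that, at some time, is a connected component of the intersection graph of the living intervals.

**Proposition 9.** There are at most $(4B+7)N$ clusters, where $B=\lceil\log\log4N\rceil$.

### 3.1 Proposition 9 implies Theorem 2

Rescale the axes monotonically so that $P$ has integer vertices. Take a cover by $N=\theta$ maximal rectangles; these have integer corners. To $R=[x_1,x_2]\times I$ associate the interval $I$ with lifetime $(x_1-\eta_R,\,x_2+\eta_R)$. Choose the numbers $\eta_R\in(0,\frac12)$ distinct, and larger for rectangles of smaller height.

Suppose that the lifetimes of distinct rectangles $R=H\times I$ and $R'=H'\times I'$ meet, and that $I\subseteq I'$. Then $H$ meets $H'$, so $(H\cup H')\times I$ is a rectangle in $P$. Maximality of $R$ gives $H'\subseteq H$, and maximality of $R'$ then gives $I\ne I'$. So $\eta_R>\eta_{R'}$, and (M) holds.

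Every strip comes from a chord at a half-integer abscissa, and that chord is the union of a cluster. Two chords with the same cluster have the same strip, since the rectangles of the cluster cover the region between them. So $\sigma$ is at most the number of clusters.

### 3.2 Encoding a cluster by two intervals

Fix a cluster $C$, and let $J$ be its union. Let $\ell$ be the last birth time of a member. Let $x\ge\ell$ be the event immediately after which $C$ is first a component. At most $N$ clusters have $x=\ell$, one for each birth. Assume from now on that $x>\ell$.

A *guard* is an interval outside $C$ that meets $J$ and is alive at some time in $(\ell,x)$. Some guard is alive at each time in $(\ell,x)$, and all guards die by time $x$. Some guard is born before $\ell$. By (M), applied to the youngest member of $C$, no guard born before $\ell$ contains $J$.

A guard is a *record* if it dies later than every guard born before it. List the records in order of birth. The first does not contain $J$, and the last dies at time $x$.

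If no record contains $J$, then $J$ contains an endpoint of the last record. So $C$ is the component covering that endpoint just after that record dies. There are at most $2N$ such clusters.

Otherwise, let $f$ be the first record containing $J$, and let $g$ be the preceding record. Every guard born before $f$ dies by time $\delta(g)$, and one of them is alive at time $\beta(f)$. Hence
$$\beta(g)<\beta(f)<\delta(g)<\delta(f).$$
Put
$$F(g,f)=\{h:\ \beta(h)<\beta(f),\ \ \delta(h)>\delta(g)\}.$$
This family contains $C$. Any other member meeting $J$ would be a guard born before $f$ and dying after $g$, which is impossible. So $C$ is a component of $F(g,f)$.

By (M), $g\not\subseteq f$. We count the clusters for which $g$ extends below $f$; the case where it extends above is symmetric. Since $g$ meets $J\subseteq f$ without containing it, the top endpoint of $g$ lies in $J$. Thus the pair $(g,f)$ determines $C$, as the component of $F(g,f)$ covering that endpoint. Write $J(g,f)=J$.

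Regard these pairs as the edges of a bipartite graph on two copies of the family. It remains to show that this graph has at most $2N(B+1)$ edges, since
$$N+2N+2\cdot2N(B+1)=(4B+7)N.$$

**Lemma 10.** Let $(g,f)$ be an edge.

**(a)** If $(g,f')$ is an edge with $\beta(f')>\beta(f)$, then $f\subseteq J(g,f')$. If also $(g',f)$ is an edge with $\delta(g')>\delta(g)$, then $g'\subseteq f'$.

**(b)** If $(g',f)$ is an edge with $\delta(g')<\delta(g)$, then $J(g,f)$ is disjoint from $J(g',f)$ and contained in $g'$. If also $(g,f')$ is an edge with $\beta(f')<\beta(f)$, then $f'\subseteq g'$.

*Proof.* (a) The interval $f$ belongs to $F(g,f')$ and contains the top of $g$. So it belongs to the component with union $J(g,f')$. The interval $g'$ also belongs to $F(g,f')$, and it meets $f$. Hence $g'\subseteq J(g,f')\subseteq f'$.

(b) The family $F(g',f)$ contains $g$ and all of $F(g,f)$. So $g\cup J(g,f)$ is covered by one component of $F(g',f)$. That component extends below $f$. It is therefore disjoint from $J(g',f)\subseteq f$, and lies below it. Since $g'$ reaches from below $f$ up into $J(g',f)$, it contains $J(g,f)$. Finally, part (a) applied to the edge $(g,f')$ gives $f'\subseteq J(g,f)$. ∎

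### 3.3 Counting the edges

We use the halving argument familiar from ordered graphs with a forbidden path (see, for example, [9]). We apply it to the logarithmically many dyadic scales rather than to the vertices.

Renumber the endpoints as integers in $[1,2N]$, preserving their order and equalities. The *level* $\lambda(h)$ is the largest $i$ such that $h$ contains a multiple of $2^i$. That multiple is unique; call it $c(h)$. Levels have $B$ binary digits. If $h\subseteq h'$, then $\lambda(h)\le\lambda(h')$, and equality implies $c(h)=c(h')$.

**Edges with equal levels.** Consider the edges with $\lambda(g)=\lambda(f)$. At each $g$, discard the one with earliest $\beta(f)$. For any remaining edge $(g,f)$, Lemma 10(a) gives an interval $f'\subseteq J(g,f)\subseteq f$ of the same level as $f$. Hence $c(f)\in J(g,f)$. By the disjointness in Lemma 10(b), this happens for at most one edge at each $f$. So there are at most $2N$ edges with equal levels.

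**Edges with unequal levels.** Classify these edges by the most significant bit in which $\lambda(g)$ and $\lambda(f)$ differ. There are $B$ classes. In a connected component of one class, all levels agree above that bit, and the bit is constant on each side of the bipartition. So one of two cases holds throughout the component.

- *Every $g$ has higher level than every $f$.* Then $g'\subseteq f'$ is impossible. By Lemma 10(a), each edge $(g,f)$ of the component has the latest $\beta(f)$ among the component's edges at $g$, or the latest $\delta(g)$ among its edges at $f$.
- *Every $f$ has higher level than every $g$.* Then $f'\subseteq g'$ is impossible. By Lemma 10(b), the same holds with "earliest" in place of "latest".

In either case the component has no more edges than vertices. Each class therefore has at most $2N$ edges, and the graph has at most $2N(B+1)$. This proves Proposition 9 and Theorem 2. ∎

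## 4. Proof of Theorem 3

We reuse the map (2), now with closed rectangles. A boundary point of a rectangle in a family is *exposed* if it lies in no other rectangle. A *frame* consists of $r$ black rectangles, $r$ white rectangles and $m$ *probes*, as follows.

- Each black rectangle has a *top port*, an exposed point in the relative interior of its top side.
- Each white rectangle has a *left port*, an exposed point in the relative interior of its left side. Its top-left corner is also exposed.
- A probe is a vertical segment whose relative interior is covered by the interiors of the rectangles. It runs from an exposed point inside the bottom side of some rectangle to an exposed point inside the top side of a white rectangle. Different probes use different pairs of rectangles.

These conditions can be maintained under small perturbations. So we may assume that vertical sides, top ports and probes all have distinct abscissae, and that horizontal sides and left ports all have distinct ordinates. The probes are then chords of the union with different vertical ranges. Hence the union has $\sigma\ge m$ and $\theta\le2r$.

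Let $A=G$ be a frame, with left ports $U$ and top ports $W$. Form the copies $A_w$ and $G_u$ by (2), with $\varepsilon$ small. By the distinctness of coordinates, the following points stay exposed:

- the endpoints of all copied probes;
- the top ports in each $A_w$;
- the left ports and white top-left corners in each $G_u$.

The white corner above $u$ in $A_w$ also stays exposed. The only other copy near it is $G_u$, and in the coordinates of $G$ the corner lies just above the exposed point $w$.

Near $z=\pi(u,w)$, the copy $A_w$ is the half-plane $x\ge z_x$, and $G_u$ is the half-plane $y\le z_y$. Choose $\eta>0$ sufficiently small in terms of $\varepsilon$. Move the top port at $z$ to $z-(\eta,0)$ and the left port to $z+(0,\eta)$. Both are exposed again.

The chord through $z+(\eta,0)$ is a new probe. Upward, it ends next to the exposed white corner in $A_w$. Downward, it follows a slight shift of the chord of $G_u$ below $w$, and ends at an exposed point of a bottom side. Its two end rectangles lie in $A_w$ and $G_u$, so each pair $(u,w)$ gives a new pair of rectangles.

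We obtain a frame with $r'=2r^2$ and $m'=2rm+r^2$. Thus
$$2r'=(2r)^2,\qquad \frac{m'}{2r'}=\frac m{2r}+\frac14 .$$
Start with two disjoint squares and no probes. After $j$ steps there are $2^{2^j}$ rectangles, and their union has $\sigma\ge(j/4)\,\theta$. Both $\sigma$ and $\theta$ add over components, so some component satisfies the same inequality. It has $O(2^{2^{j+1}})$ vertices. ∎

## 5. What remains open

The worst ratio $\theta/\alpha$ now lies between $\Omega(\log\log n)$ and Franzblau's $O(\log n)$, and we do not determine its exact order. We also do not decide whether rectangle cover has a constant-factor approximation. By Theorems 1 and 3, such an algorithm must differ from the strip algorithm, and its analysis must use a stronger lower bound than antirectangles.
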